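\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{question}[thm]{Question}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\bb}{\mathbf b}
\newcommand{\tG}{\widetilde\Gamma}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\sm}{\smallsetminus}

\title{Lagrangian spheres in surfaces in $\PP^3$ which are not vanishing cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every smooth surface of sufficiently large degree in $\PP^3$ contains a Lagrangian sphere which is homologous to a vanishing cycle, but is not the vanishing cycle of any nodal degeneration, even up to homeomorphism. The obstruction is the fundamental group of the complement. We determine exactly which groups occur in surfaces of even degree.
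\end{abstract}

\maketitle

\section{Introduction}
\noindent
When a complex surface degenerates to the node $z_0^2+z_1^2+z_2^2=0$, the real points of the nearby surfaces
$$z_0^2+z_1^2+z_2^2=\epsilon,\qquad \epsilon>0,$$
form a Lagrangian sphere which shrinks to the singular point. Such vanishing cycles are the main source of Lagrangian spheres in algebraic geometry, and Donaldson \cite{donaldson} asked whether they are the only one.

\begin{question}\label{q}
Is every Lagrangian sphere in a complex projective manifold the vanishing cycle of a nodal degeneration?
\end{question}

\noindent
Greer \cite{greer} found counterexamples among rigid Calabi--Yau threefolds, and left open the case of surfaces. There, Sheridan and Smith \cite{ss} obtained a positive answer for certain K3 surfaces, up to isomorphism in the Fukaya category. Vanishing cycles also play a central role in recent work on Horikawa surfaces \cite{aak}.

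An argument by rigidity needs a variety with no nodal degenerations. We show that the answer is negative in the opposite situation, for ordinary surfaces in $\PP^3$. Let $X_d\subset\PP^3$ be a smooth surface of degree $d$, with the Fubini--Study form.

\begin{thm}\label{main}
For all sufficiently large $d$, there is a Lagrangian sphere $L\subset X_d$, homologous to a vanishing cycle, such that the pair $(X_d,L)$ is not homeomorphic to any pair consisting of a compact complex surface and a vanishing cycle of one of its nodal degenerations.
\end{thm}

\noindent
The sphere $L$ is knotted: the fundamental group of its complement is Thompson's infinite simple group $V$. This is a special case of the following statement.

\begin{thm}\label{groups}
Let $\Lambda$ be a smooth sphere of square $-2$ in a closed, simply connected, smooth spin $4$-manifold $M$, and let $G=\pi_1(M\sm\Lambda)$. For all sufficiently large $d$, there is a Lagrangian sphere $L\subset X_d$, homologous to a vanishing cycle, with
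$$\pi_1(X_d\sm L)\cong G.$$
\end{thm}

\noindent
For $d$ even, $X_d$ is itself simply connected and spin. So Theorem \ref{groups} lists exactly the groups of Lagrangian spheres in surfaces of even degree: the symplectic structure imposes no condition beyond those of smooth topology. The vanishing cycles of degenerations inside $\PP^3$ have dual spheres, and hence simply connected complements. Thus $X_d$ contains homologous Lagrangian spheres which are not topologically isotopic. Seidel's knotted spheres \cite{seidelknot}, by contrast, are smoothly isotopic to one another. Topologically knotted Lagrangian tori were found by Vidussi and Auckly \cite{vidussi,auckly}. We learned the use of $V$ for smooth surface complements from Hughes and Ruberman \cite{hr}. Our bound on $d$ is not effective, and we say nothing about low degrees.

The plan is to change the vanishing paths of a pencil of plane sections of $X_d$ until the first two vanishing cycles coincide and all the others lie in the kernel of a homomorphism onto $G$. The first two thimbles then form $L$. We use the stable Hurwitz calculus of Kharlamov--Kulikov and Auroux \cite{kk,auroux}, and the theory of framed mapping class groups \cite{cs,ps}. The difficulty is that $X_d$ is given in advance, so we cannot stabilize by fiber sums. Section \ref{pencils} shows that the pencil already contains a long periodic word on a subsurface of bounded genus. Section \ref{positivity}, which is the heart of the proof, shows that this word can be rewritten using only curves in the kernel.

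\section{Framed Surfaces}
\noindent
Until Section \ref{complement}, a real surface is compact and oriented, and each component has nonempty boundary. A \emph{framing} is a nowhere zero vector field. It gives every oriented curve a winding number $w$, normalized so that the winding numbers of the boundary add up to $\chi$. Embeddings of framed surfaces are required to preserve $w$. An embedding is \emph{non-separating} if its image lies in the interior and has connected complement.

Let $R$ be connected and framed. A simple closed curve in $R$ is \emph{admissible} if it is non-separating and has $w=0$. Let $\Gamma_R$ be the group of mapping classes which preserve the framing up to homotopy rel boundary. The twist $T_\gamma^k$ changes the framing by
\begin{equation}\label{twist}
k\,w(\gamma)[\gamma]\in H_1(R)\cong H^1(R,\partial R).
\end{equation}
Call $R$ \emph{large} if it is connected of genus at least $10$. We quote two results.

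\begin{itemize}
\item[(F1)] \cite[Thm.~B]{cs} If $R$ is large, then $\Gamma_R$ is generated by finitely many twists in admissible curves. If $R^+$ is obtained from $R$ by attaching a band, and $a\subset R^+$ is an admissible curve meeting $R$ in a single arc, then $\Gamma_{R^+}$ is generated by $\Gamma_R$ and $T_a$.
\item[(F2)] \cite{rw,kawazumi} In genus at least $2$, the framings with given boundary values form two orbits under the mapping class group. They are distinguished by an Arf invariant, which is additive and can be changed inside any one-holed torus.
\end{itemize}

\begin{prop}\label{cc}
Let $R$ be a framed surface, possibly disconnected. It has a non-separating embedding in every connected framed surface $S$ of sufficiently high genus. Two such embeddings, with complements of genus at least $2$, differ by an element of $\Gamma_S$. In particular, if $S$ is large, then $\Gamma_S$ is transitive on admissible curves.
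\end{prop}
\begin{proof}
Let $C$ be the connected surface with boundary $\partial R\sqcup\partial S$ and Euler characteristic $\chi(S)-\chi(R)$. The framing along $\partial C$ extends over $C$ by Poincar\'e--Hopf. After adjusting the Arf invariant inside $C$, (F2) identifies $R\cup C$ with $S$. Given two embeddings, their complements have the same Arf invariant by additivity, so (F2) identifies them rel boundary.
\end{proof}

\noindent
A \emph{word} in $R$ is a finite sequence $v_1\cdots v_k$ of admissible curves, called its \emph{letters}. Its \emph{product} is $T_{v_1}\cdots T_{v_k}$. Hurwitz equivalence $\sim$ is generated by $uv\sim T_u(v)\,u$. Let $\tG_R$ be the group with the admissible curves as generators and these relations, and write $[W]$ for the class of a word $W$. An element of $\tG_R$ conjugates letters by applying its image in $\Gamma_R$. Hence the kernel $K_R$ of $\tG_R\to\Gamma_R$ is central. An inclusion $R\subset S$ induces maps $\tG_R\to\tG_S$ and $K_R\to K_S$, and we use the same symbol for an element and its image.

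Call a word \emph{central} if its product fixes every curve. The following rules are immediate from the Hurwitz relation; compare \cite[Lemma 6]{auroux}.
\begin{itemize}
\item[(H1)] Any subsequence of a word can be moved, unchanged, to either end.
\item[(H2)] If the product of $W$ fixes every letter of $W'$, then $WW'\sim W'W$.
\item[(H3)] Let $Z$ be central. If $\phi$ is generated by twists in letters of $W$, then $ZW\sim\phi(Z)W$. If $\phi$ is generated by twists in letters of $Z$, then $Z\sim\phi(Z)$.
\end{itemize}

\begin{prop}\label{stable}
Let $R$ be large, and let $\Delta$ be a central word whose letters generate $\Gamma_R$. If $[W]=[W']$, then $W\Delta^e\sim W'\Delta^e$ for all large $e$.
\end{prop}
\begin{proof}
In the monoid of words modulo $\sim$, the element $\Delta$ is central. Every letter divides it, by (H3), (H1) and transitivity. So inverting $\Delta$ gives a group, which is $\tG_R$.
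\end{proof}

\noindent
Finally, let $\bb=b_1\cup\dots\cup b_r$ be disjoint co-oriented curves in $R$ with connected complement. Recording the crossings of a loop with $\bb$ gives a surjection $\pi_1R\to\FF$ onto the free group of rank $r$, the \emph{crossing homomorphism}.

\begin{prop}\label{cut}
Suppose that $w(b_i)=1$ for all $i$, and that $R\sm\bb$ is large. If the image of $g\in\tG_R$ is supported away from $\bb$, then $g=x\zeta$ with $x\in\tG_{R\sm\bb}$ and $\zeta\in K_R$.
\end{prop}
\begin{proof}
Regard the image of $g$ as a mapping class of the cut surface. It changes the framing there by a class in the kernel of $H_1(R\sm\bb)\to H_1(R)$. This kernel is spanned by the classes $[b_i^+]-[b_i^-]$, where $b_i^\pm$ are the two sides of $b_i$. By \eqref{twist}, we can cancel the change using the elements $T_{b_i^+}T_{b_i^-}^{-1}$, which are trivial in $R$. Now apply (F1) to $R\sm\bb$.
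\end{proof}

\section{Pencils of Curves}\label{pencils}
\noindent
For each $m$, fix a generic polynomial $Q_m(x,y)$ of degree $m$. Let $F_m$ be the intersection of the curve $Q_m=0$ with a big ball, framed by the Hamiltonian vector field of $Q_m$. Each of its $m$ boundary curves has winding number $2-m$. Let $\tau_m$ be the product of the boundary twists.

A Lefschetz pencil of plane sections of $X_m$ has fiber $F_m$, once the base points are removed. Its vanishing cycles form a central word $\Delta_m$ with product $\tau_m$. All such pencils are deformation equivalent. The surface $F_m$ is also the Milnor fiber of an ordinary $m$-fold point of a curve, and a morsification gives a word $\Phi_m$. The surface $Q_m(x,y)=z^m$ shows that $\Delta_m\sim\Phi_m^m$. When $F_m$ is large, the letters of $\Phi_m$ generate $\Gamma_{F_m}$ \cite{ps}.

\begin{prop}\label{degen}
For $3\le m<n$, there are a non-separating embedding $F_m\subset F_n$ and a word $A_{m,n}$ in $F_n$, whose product is supported away from $F_m$, with the following properties.
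\begin{itemize}
\item[(a)] $\Delta_n\sim A_{m,n}^{n-m}\Delta_m$.
\item[(b)] Let $q\ge3$ and $d>n+q$. The embedding $F_m\subset F_d$ extends to a non-separating embedding of $F_n$, and there is a copy of $F_q$ disjoint from $F_n$, such that
$$A_{m,d}\sim A_{m,n}\,\Phi_q\,E,$$
where the letters of $E$ are disjoint from $F_m$.
\item[(c)] If $q\ge3$, $C\ge1$ and $n>Cq$, then $\Delta_n\sim\Phi_q^{Cn}E$ for some copy of $F_q$ in $F_n$ and some word $E$.
\end{itemize}
\end{prop}
\begin{proof}
Let $P$ be a generic polynomial of degree $n$, and let $A_{m,n}$ be the word of the family of affine curves
$$P+uQ_m=0,\qquad u\in\C,$$
based at a large real value $u_0$. Fix a ball $B_0$ cutting out $F_m$. For $|u|\ge u_0$, the part of the curve inside $B_0$ is close to $Q_m=0$, and these parts form a trivial bundle with fiber $F_m$. This gives the embedding, and the statement about the product. The complement of $F_m$ is a punctured cyclic cover of $\PP^1$, of the form $s^{n-m}=-\bar Q_m/\bar P$, where bars denote leading forms. It is therefore connected. Changing $P$ changes these data only by a diffeomorphism and Hurwitz moves.

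(a) Consider the surface $P+(u_0+z^{n-m})Q_m=0$ of degree $n$, with the pencil of planes $z=\mathrm{const}$. Over $\C$ it is pulled back from the family above, so its word is $A_{m,n}^{n-m}$. The only singularity of its plane section at infinity is the point $[0:0:1:0]$. There the surface has an ordinary $m$-fold point, whose tangent cone is the cone over the projective curve $Q_m=0$. A small generic perturbation smooths this point and contributes the word $\Delta_m$, supported in $F_m$. The result is a Lefschetz pencil on a smooth surface of degree $n$. We use the resulting identification of the fiber with $F_n$.

(b) Let $P'$ be a polynomial of degree $d-n$ with $P'(0,0)=1$ and an ordinary $q$-fold point at $(1,0)$, and otherwise generic. Compute $A_{m,d}$ from a slight perturbation of
$$P(x,y)\,P'(\epsilon x,\epsilon y).$$
Choose a ball $B\supset B_0$ which cuts out $F_n$ from $P+uQ_m=0$ for $|u|\le u_0$, and then take $\epsilon$ small. Over $|u|\le u_0$, the critical points inside $B$ contribute $A_{m,n}$. Those outside $B$ have vanishing cycles disjoint from $F_n$, and they include the block $\Phi_q$ coming from the $q$-fold point at $u=0$. Over $|u|\ge u_0$, the trivial bundle with fiber $F_m$ persists, so the remaining vanishing cycles miss $F_m$. The complement of $F_n$ is connected, because at $u=0$ every end of $P=0$ meets the connected curve $P'(\epsilon x,\epsilon y)=0$.

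(c) The surface $(x-z^C)^q+y^q+x^n+y^n=0$ has degree $n$. In the coordinate $x'=x-z^C$, its equation at the origin is $x'^q+y^q+z^{Cn}$ plus terms of higher weight. After a small generic perturbation, the critical points of $z$ near the origin therefore contribute $\Phi_q^{Cn}$.
\end{proof}

\noindent
The surfaces $X_m$ are simply connected. We also need a pencil whose total space has a large fundamental group.

\begin{prop}\label{irregular}
For every $r$, there are connected framed surfaces $\Sigma$ of arbitrarily high genus, with at least two boundary curves, all of winding number $-4$, carrying:
\begin{itemize}
\item[(i)] $r$ disjoint curves $\bb'$ of winding number $1$, with connected complement;
\item[(ii)] a word $Z_\Sigma$ whose product is the product $\tau_\Sigma$ of the boundary twists, whose letters lie in the kernel of the crossing homomorphism of $\bb'$, and one of whose letters is admissible in $\Sigma\sm\bb'$.
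\end{itemize}
\end{prop}
\begin{proof}
Let $B$ be a non-hyperelliptic curve of high genus, and let $Y\subset B^3$ be a general member of the very ample class $H=K_{B^3}$. Then $K_Y=2H$. The class $H$ separates $3$-jets at a general point, so some member of $|H|$ on $Y$ has a cusp. Take a Lefschetz pencil passing close to this member. Let $\overline\Sigma$ be its fiber, and let $\Sigma$ be obtained by removing discs around the base points.

Divide a $2$-form vanishing doubly along the fiber at infinity by the differential of the pencil. This gives $1$-forms on the fibers with zeros of order $3$ at the base points, and hence the framing. The vanishing cycles have winding number zero and form a factorization $Z_\Sigma$ of $\tau_\Sigma$. Because of the cusp, we may assume that two letters meet once, so that they span a one-holed torus $T$. All letters are conjugate under monodromy, so all are non-separating.

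The surjection $\pi_1\overline\Sigma\to\pi_1Y\to\pi_1B\to\FF$ kills every letter, so it factors through the closed surface obtained by collapsing $T$. Every surjection from a closed orientable surface group onto a free group has the same kernel as the crossing homomorphism of some system of curves with connected complement \cite{gkz}. This gives $\bb'$, disjoint from $T$. Pushing one of these curves across a base point, or across $T$, changes its winding number by $\pm3$ or $\pm2$ respectively, and does not change the kernel. Both signs are available since the complement is connected. So we can make all the winding numbers equal to $1$.
\end{proof}

\section{The Construction}
\noindent
Fix $M$, $\Lambda$ and $G$ as in Theorem \ref{groups}, and let $t\in G$ be a meridian. Then $t^2=1$, and $t$ normally generates $G$. Since $[\Lambda]$ is primitive, $G$ is perfect. We first turn $M$ into a relation among Dehn twists. The argument is a framed version of the construction of achiral Lefschetz fibrations by Etnyre and Fuller \cite{ef}.

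\begin{prop}\label{seed}
There are a framed surface $P$, obtained by attaching bands to an annulus with core $c$, a homomorphism $\rho:\pi_1P\to G$ with $\rho(c)=t$, and simple closed curves $v_i\subset P$, such that
$$w(c)=w(v_i)=0,\qquad \rho(v_i)=1,\qquad T_c^2=\prod_i T_{v_i}^{\pm1}.$$
\end{prop}
\begin{proof}
Build the exterior of $\Lambda$ from its boundary $\RP^3$ using handles of positive index, with a single $4$-handle. Let $Y_1$ and $Y_2$ be the levels after the $1$-handles and the $2$-handles. Then $Y_1$ is a connected sum of $\RP^3$ with copies of $S^1\times S^2$, and $Y_2$ is a connected sum of copies of $S^1\times S^2$. A page of an open book on either one comes with a homomorphism $\rho$ to $G$.

Call an open book \emph{adapted} if its page is framed and is obtained by attaching bands to an annulus with core $c$, where $w(c)=0$ and $\rho(c)=t$, and if its monodromy is $T_c^2$ times a product of positive and negative twists in curves with $w=0$ and $\rho=1$. Positive and negative Hopf stabilizations preserve this property. Indeed, the new curve is null-homotopic in the $3$-manifold, and we can frame the new band so that it has $w=0$. The framing of the page trivializes the supported contact structure. In this trivialization, the rotation number of a Legendrian curve on a page is its winding number.

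Start with the annulus and the monodromy $T_c^2$ on $\RP^3$. Add bands without changing the monodromy to obtain an adapted open book on $Y_1$, framing them so as to induce the spin structure of $M$. Stabilize once negatively, so that the contact structure is overtwisted. In the complement of an overtwisted disc, the attaching link of the $2$-handles has a Legendrian realization with handle framings $\mathrm{tb}-1$ and with any rotation numbers of the correct parity \cite[Ch.~7]{ce}. That parity is even, because the spin structure extends over the handles. So we take all rotation numbers to be zero. After positive stabilizations the link lies on a page, and the surgery multiplies the monodromy by the twists in its components \cite{giroux,etnyre}. Thus $Y_2$ has an adapted open book.

Its plane field has $c_1=0$, as does that of the open book on $Y_2$ with trivial monodromy. Since $H^2(Y_2)$ is torsion-free, the two plane fields are homologous. By Giroux--Goodman \cite{gg}, the two open books have a common stabilization by positive and negative Hopf bands. We obtain an adapted open book whose monodromy also equals $\prod T_{u_j}^{\pm1}$, where the curves $u_j$ are null-homotopic in $Y_2$ and linearly independent in the homology of the page.

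This product preserves the framing, so $w(u_j)=0$ for all $j$. Otherwise the first twist with $w\ne0$ would contribute a term \eqref{twist} which the later ones could not cancel. Equating the two expressions for the monodromy gives the relation.
\end{proof}

\noindent
We now place $P$ in a plane curve. Write $P$ as a disc with bands, so that $c$ runs once over the first band and over no other. For each band, attach a second band closing up its cocore to a curve $b_i$, and frame it so that $w(b_i)=1$. The curve $c$ meets $b_1$ once and misses the other $b_i$.

Next, choose finitely many conjugates of $t$ which generate $G$, and list each of them twice. For each entry of the list, take the boundary connected sum with a \emph{spare torus}. This is a one-holed torus spanned by curves $a_i$ and $b_i$ with $w(a_i)=0$ and $w(b_i)=1$. Let $\bb=b_1\cup\dots\cup b_r$ be the union of all the $b_i$. The crossing homomorphism identifies $\pi_1P$ with a free factor of $\FF$. Define a surjection $\FF\to G$ by using $\rho$ on this factor and sending the spare generators to the listed conjugates.

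By Proposition \ref{cc}, the resulting surface has a non-separating embedding in some $F_\ell$ whose complement contains a subsurface $Q$ of genus $12$ with one boundary curve. We may take $Q=Q_0\natural Q_1\natural Q_2$, with $Q_0$ of genus $10$, where $Q_1$ is a one-holed torus containing a non-separating curve $e$, and $Q_2$ is a one-holed torus containing a curve $e'$ with $w(e')=1$. The curves $c$ and $v_i$ are admissible in $F_\ell$. Indeed, a null-homologous simple curve has odd winding number, so they are nonzero in $H_1(P)$, and $F_\ell\sm P$ is connected.

The integer $\ell$ is now fixed. For $n>\ell$, let $S=F_n$, containing $F_\ell$ as in Proposition \ref{degen}. Let $\rho_0:\pi_1S\to\FF$ be the crossing homomorphism of $\bb$, and let $\rho:\pi_1S\to G$ be the composite.

Call a letter \emph{good} if it lies in $\ker\rho$, and a word good if all its letters are good. Let $\cS\subset\tG_S$ be the subgroup of elements whose images preserve $\ker\rho$. It contains the good letters, the element $c^2$, and every element whose image is supported away from $\bb$. Call a letter \emph{standard} if it is conjugate in $\cS$ to an admissible curve of $S\sm\bb$. Standard letters are good, and they are all conjugate in $\cS$.

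We will recognize standard letters by the following criterion.

\begin{itemize}
\item[(St)] A good letter $v$ is standard if it meets some curve $v'\in\ker\rho$ exactly once, and both curves miss $Q_0$.
\end{itemize}

\noindent
To see this, join a neighborhood of $v\cup v'$ to $Q_0$ by a band. This gives a large surface $R$ on which $\rho$ is trivial. Then $\tG_R$ maps into $\cS$, and it carries $v$ into $Q_0$.

\begin{prop}\label{band}
Let $R\subset S$ be a connected subsurface containing $Q$, and let $R^+\subset S$ be obtained by attaching a band. Let $\gamma$ be a loop in $R^+$ running once over the band. Then there is an admissible curve $v\subset R^+$ which runs once over the band, meets $e$ once, misses $Q_0$, and has $\rho_0(v)$ conjugate to $\rho_0(\gamma)$. If $\rho(\gamma)=1$, then $v$ is standard.
\end{prop}
\begin{proof}
Start with a simple curve which runs once over the band, meets each of $e$ and $e'$ once, and misses $Q_0$. Cut $R$ along $e$, and drag one of the two new boundary curves around a loop $\eta$ in $R\sm(e\cup Q_0\cup Q_2)$. Since $\rho_0$ is trivial on $Q$, this inserts $\rho_0(\eta)$ into the image of our curve, and $\rho_0(\eta)$ can be any element of $\rho_0(\pi_1R)$. So we can arrange the required image. A power of $T_{e'}$ then makes the winding number zero. The last assertion follows from (St).
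\end{proof}

\begin{prop}\label{gen}
The curves $v_i$ are standard. Moreover, there is a word $W_0$ in standard letters such that:
\begin{itemize}
\item[(i)] $T_c$ and the twists in the letters of $W_0$ generate $\Gamma_S$;
\item[(ii)] the letters of $W_0$ disjoint from $\bb$ normally generate $\pi_1(S\sm\bb)$, and the images of all its letters normally generate $\ker(\FF\to G)$.
\end{itemize}
\end{prop}
\begin{proof}
The surface $S\sm v_i$ contains the spare tori, so its fundamental group maps onto $G$. Proposition \ref{band}, applied to a band across $v_i$, gives a curve in $\ker\rho$ which meets $v_i$ once and misses $Q_0$. So $v_i$ is standard by (St).

(i) Let $\Gamma'$ be generated by $T_c$ and the twists in all standard letters. Since $\Gamma_S$ is finitely generated, it suffices to show that $\Gamma'=\Gamma_S$. Suppose that $Q\subset R$ and $\Gamma_R\subset\Gamma'$, and that attaching a band to $R$ does not enlarge $\rho(\pi_1R)$. Then Proposition \ref{band} and (F1) give $\Gamma_{R^+}\subset\Gamma'$. Call such a band \emph{harmless}.

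Fix a spare torus. Join $Q$ by a band to a neighborhood of $c\cup b_1$, and by a second band to the spare torus. The other spare tori still generate $G$. So by dragging our torus around a loop, we can choose the second band so that $a_i$ and $c$, based in $Q$, have the same image in $G$. The resulting surface is built from $Q$ by four bands, along $b_1$, $c$, $b_i$ and $a_i$ in this order. The second is traversed by $c$ itself, and the other three are harmless. Hence $T_{a_i}\in\Gamma'$.

Now start from $S\sm\bb$, whose group lies in $\Gamma'$, and attach a band across each $b_i$. Do the spare ones first, using the curves $a_i$ and (F1). After that the image in $G$ is everything, so the remaining bands are harmless. We end with the complement of $r$ discs in $S$. Every admissible curve of $S$ is isotopic to an admissible curve of this complement, so $\Gamma'=\Gamma_S$.

(ii) A non-separating curve in $S\sm\bb$ with $w\ne0$ can be band-summed with an admissible curve so that it stays non-separating and $|w|$ drops by one. So the admissible curves normally generate $\pi_1(S\sm\bb)$, and finitely many suffice. Finally, cut $S$ along a non-separating curve of $S\sm(\bb\cup Q)$, and apply Proposition \ref{band} to a band across it. This realizes each relator of $G$ by a standard letter.
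\end{proof}

\section{Positivity}\label{positivity}
\noindent
For $x,y\in\cS$, write $x\succeq y$ if $x=[W]\,y$ for some good word $W$, possibly empty. Conjugation by $\cS$ preserves good letters. So $\succeq$ is a preorder which is invariant under both left and right multiplication. We will often use the following remark.

\begin{itemize}
\item[(D)] Let $R\subset S\sm\bb$ be large. Suppose that $\xi\in\cS$ commutes with $\tG_R$, and that $\xi\succeq v$ for one admissible curve $v$ of $R$. Then the same holds for all admissible curves of $R$. Hence $\xi^k\succeq x^{\pm1}$ whenever $x$ is a product of at most $k$ such curves and their inverses.
\end{itemize}

\noindent
Write $\delta_j=[\Delta_j]$ for an embedded copy of $F_j$, and write $\delta=\delta_n$. The element $\delta$ is central in $\tG_S$.

\begin{prop}\label{pos}
If $n$ is sufficiently large, there is $N\ge1$ such that
$$\delta^N\succeq\delta_\ell^{2N},\qquad\text{and}\qquad \delta^N\succeq v\ \text{ for every standard letter } v.$$
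\end{prop}

\noindent
The idea is as follows. By Proposition \ref{degen}, $\delta$ is good apart from about $n$ twists around curves enclosing $\bb$. We trade these for about $n/4$ copies of the good word $Z_\Sigma$. The error is supported in regions which do not enclose $\bb$. In such regions $\delta$ has a surplus of positive twists, which grows faster than $n$.

\begin{proof}
\emph{Step 1: choices independent of $n$.} By Propositions \ref{cc}, \ref{degen} and \ref{irregular}, there is a chain of non-separating embeddings
$$F_\ell\subset F_{\ell+1}\subset\Sigma\subset F_m\subset F_{m+1}.$$
Here the first and last are those of Proposition \ref{degen}, the second takes $\bb$ to $\bb'$, and $F_m\sm\Sigma$ has genus at least $22$. Let $z=[Z_\Sigma]$.

For $j=\ell,\ell+1$, Proposition \ref{cut} gives
\begin{equation}\label{inner}
\delta_j=x_j\zeta_j,\qquad x_j\in\tG_{\Sigma\sm\bb},\quad \zeta_j\in K_{F_{m+1}}.
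\end{equation}
Write $x_\ell$ and $x_{\ell+1}$ as products of at most $C_0$ admissible curves of $\Sigma\sm\bb$ and their inverses.

For $j=m,m+1$, cut $F_j\sm\Sigma$ along one curve into two large pieces $R_j'$ and $R_j''$, each meeting both $\partial\Sigma$ and $\partial F_j$. Moving a handle from one piece to the other changes the winding number of this curve by $2$, so we may assume that it is nonzero. Let $a>0$ be a common multiple of the winding numbers of all the boundary curves of the four pieces. In particular, $4$ divides $a$. For a piece or a union of pieces and $\Sigma$, say $R$, put
$$\theta(R)=\prod_{\gamma\subset\partial R}T_\gamma^{-a/w(\gamma)}.$$
This lies in $\Gamma_R$ by \eqref{twist}, since $[\partial R]=0$. The twists along shared boundary curves cancel, so
$$\tau_j^{a/(j-2)}=\theta(F_j)=\theta(\Sigma)\,\theta(R_j')\,\theta(R_j'')=\tau_\Sigma^{a/4}\,\theta(R_j')\,\theta(R_j'').$$
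Raise this to the power $j-2$ and lift it using (F1). We obtain
\begin{equation}\label{outer}
\delta_j^a=z^{a(j-2)/4}\,x_j'\,x_j''\,\zeta_j,\qquad x_j'\in\tG_{R_j'},\quad x_j''\in\tG_{R_j''},\quad \zeta_j\in K_{F_{m+1}}.
\end{equation}
The four factors on the right commute, and $z$ commutes with these factors for both values of $j$.

Call the eight elements
$$x_m',\ x_m'',\ x_{m+1}',\ x_{m+1}'',\ \zeta_\ell,\ \zeta_{\ell+1},\ \zeta_m,\ \zeta_{m+1}$$
\emph{small}. Choose $q$ so that each of the four pieces, and also $F_{m+1}$, has a non-separating embedding in $F_q$. Each small element $x$ then has a copy $\bar x\in\tG_{F_q}$. Let $C_1\ge 1$ bound the lengths of these copies in the generators and their inverses. Finally, choose
$$M_0\ge64C_0+4\ \text{ divisible by } a,\qquad N=M_0+8,\qquad q'>2q^2C_1N.$$

\emph{Step 2: the surplus.} Let $n$ be large. Apply Proposition \ref{degen}(b) to $A_{\ell,n}$. It gives an embedding $F_{\ell+1}\subset S$ and a disjoint copy of $F_{q'}$, with
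$$[A_{\ell,n}]\succeq[A_{\ell,\ell+1}]\,[\Phi_{q'}].$$
By part (a), $[A_{\ell,\ell+1}]=\delta_{\ell+1}\delta_\ell^{-1}$. Put
$$u=\delta_{\ell+1}^{\,n-\ell}\,\delta_\ell^{\,1-(n-\ell)},\qquad y=\delta u^{-1}.$$
Part (a) gives $\delta=[A_{\ell,n}]^{n-\ell}\delta_\ell$, so $y\succeq[\Phi_{q'}]^{n-\ell}$. Part (c), with $C=2qC_1N$, gives a copy of $F_q$ in $F_{q'}$ with
$$[\Phi_{q'}]^{q'}=\delta_{q'}\succeq\delta_q^{\,2C_1Nq'}.$$
For large $n$ it follows that $y\succeq\delta_q^{\,C_1Nn}$. By (D),
$$y\succeq\bar x^{\,k}\qquad\text{for every small } x \text{ and all } |k|\le Nn.$$

By Proposition \ref{cc}, the embedding of $F_{\ell+1}$ extends to a non-separating embedding $F_{m+1}\subset S$. We claim that
\begin{equation}\label{small}
x^k\succeq y^{-1}\qquad\text{for every small } x \text{ and all } |k|\le Nn.
\end{equation}
Suppose first that $x=\zeta_j$. The two copies of $F_{m+1}$ differ by an element of $\Gamma_S$, so $\bar x$ is conjugate to $x$. Since $x$ is central, $\bar x=x$.

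Otherwise $x$ is supported in one of the four pieces. This piece is non-separating in $S\sm F_{\ell+1}$, because its companion piece joins $\Sigma\sm F_{\ell+1}$ to the outside. Its copy in $F_q$ is non-separating there too. So $x=g\bar xg^{-1}$ for some $g\in\tG_{S\sm F_{\ell+1}}$. This $g$ lies in $\cS$. It commutes with $\delta$ and with $u$, and hence with $y$. This proves \eqref{small}.

\emph{Step 3: the trade.} Apply parts (a) and (b) of Proposition \ref{degen} to $A_{m,n}$, and move the resulting copy of $F_{m+1}$ onto ours by an element of $\Gamma_S$. This does not change $\delta$. Since letters disjoint from $F_m$ are good, we get
$$\delta\succeq\delta_{m+1}^{\,n-m}\,\delta_m^{\,1-(n-m)}.$$
Raise this to the power $M_0$ and substitute \eqref{outer}. The exponent of $z$ is
$$\frac{M_0}{4}\Big((m-1)(n-m)+(m-2)\big(1-(n-m)\big)\Big)=\frac{M_0(n-2)}{4}.$$
What remains is a product of six powers of small elements, with exponents at most $M_0n$ in absolute value. By \eqref{small},
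$$\delta^{M_0}\succeq z^{M_0(n-2)/4}\,y^{-6}.$$

The word $Z_\Sigma$ is good, it is central in $\Sigma$, and it has a letter admissible in $\Sigma\sm\bb$. So (D) gives $x_j^{\pm1}\succeq z^{-C_0}$ for $j=\ell,\ell+1$. Let $k$ be $0$ or $2N$. By \eqref{inner} and \eqref{small}, for large $n$,
$$u^8\delta_\ell^{-k}\succeq y^{-2}\,z^{-C_0(16n+k)}.$$
Since $\delta=yu=uy$, we conclude that
$$\delta^N\delta_\ell^{-k}=\delta^{M_0}\,y^8\,u^8\delta_\ell^{-k}\succeq z^{\,M_0(n-2)/4-C_0(16n+k)}.$$
The exponent is at least $n-M_0/2-2NC_0$, which is positive for large $n$. The case $k=2N$ gives the first inequality. The case $k=0$ gives $\delta^N\succeq z\succeq v$ for one standard letter $v$. As $\delta$ is central, this holds for all of them.
\end{proof}

\noindent
Fix $n$ and $N$ as in Proposition \ref{pos}, with $n$ also large enough for the embeddings used below. Write $A=A_{\ell,n}$ and $\Delta=\Delta_n$. We now pass from equalities in $\tG_S$ to Hurwitz equivalences.

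\begin{prop}\label{hurwitz}
For all sufficiently large $k$, we have $A^k\Delta_\ell\sim c\,c\,W$, where $W$ is a good word containing the letters of $W_0$.
\end{prop}
\begin{proof}
Let $p=2N(n-\ell)$. By Propositions \ref{degen}(a) and \ref{pos},
$$[A]^p=\delta^{2N}\delta_\ell^{-2N}\succeq\delta^N.$$
So there are good words $Z$ and $Y=Y'Z$ with $[Z]=\delta^N$ and $[Y]=[A]^p$. The word $Z$ is central and nonempty. It suffices to treat each residue class of $k$ modulo $p$ separately.

Let $\cB\subset\cS$ be the subgroup generated by the standard letters. Every $x\in\cB$ satisfies $\delta^{Ni}\succeq x^{\pm1}$ for large $i$. The group $\cB$ contains $K_{F_\ell}$ and $K_{F_{\ell+1}}$, since these central subgroups are conjugate to their copies in $S\sm F_\ell$. Hence $\cB$ contains $c^2$, by Propositions \ref{seed} and \ref{gen}. It contains $\delta_\ell$ and $[A_{\ell,\ell+1}]$, by Proposition \ref{cut}. Also $[A]\succeq[A_{\ell,\ell+1}]$, by Proposition \ref{degen}(b). So our residue class contains some $k_0\ge n-\ell$ with $[A]^{k_0}\delta_\ell\succeq c^2[W_0]$. In other words, there is a word
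$$O=c\,c\,W_0W_1,\qquad W_1\text{ good},\qquad [O]=[A^{k_0}\Delta_\ell].$$

Say that a word is \emph{divisible} by $\Delta^e$ if it is equivalent to $U\Delta^e$ for some word $U$. We claim that for each $e$, both $Y^iO$ and $A^{pi}\Delta$ are divisible by $\Delta^e$ when $i$ is large.

For the first, the letters of $O$ generate $\Gamma_S$. By (H2) and (H3), we may replace each copy of $Z$ in $Y^iO$ by an arbitrary conjugate, and so make it contain any prescribed letter. Now use (H1).

For the second, put $B=A^{n-\ell}$. Then $B\Delta_\ell\sim\Delta$, and $B$ commutes with $\Delta_\ell$ by (H2). By Proposition \ref{degen}(c), $\Delta$ contains $\Delta_{\ell+1}^2$, and hence $\Delta_\ell^2$ for some non-separating copy of $F_\ell$. By Proposition \ref{cc} and (H3), we may take this copy to be ours. So $\Delta\sim\Delta_\ell^2B'$ for some word $B'$. Therefore $B^2\Delta\sim\Delta^2B'$, and the claim follows by induction.

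By Proposition \ref{stable}, choose $e\ge1$ with $Y\Delta^e\sim A^p\Delta^e$. Since $A^{k_0}\Delta_\ell$ is divisible by $\Delta$, the claim gives $i_0$ with
$$Y^{i_0}O\sim\Delta^eU',\qquad A^{pi_0+k_0}\Delta_\ell\sim\Delta^eU.$$
Then $[U]=[U']$, so $\Delta^{e'}U\sim\Delta^{e'}U'$ for some $e'$. For large $i$, the word $A^{pi}\Delta^e$ is divisible by $\Delta^{e'}$. Hence
$$Y^{i+i_0}O\sim Y^i\Delta^eU'\sim A^{pi}\Delta^eU'\sim A^{pi}\Delta^eU\sim A^{p(i+i_0)+k_0}\Delta_\ell.$$
Finally, move the two letters $c$ to the front. The other letters stay good, because $T_c^2$ preserves $\ker\rho$.
\end{proof}

\section{Complement of $L$}\label{complement}
\noindent
Let $d$ be large. By Proposition \ref{degen}, $S$ embeds in $F_d$ with
$$\Delta_d\sim(AE_0)^{d-\ell}\Delta_\ell,$$
where the letters of $E_0$ miss $F_\ell$. Move these letters to the right end. They still miss $F_\ell$, since the product of $A$ is supported away from $F_\ell$. Proposition \ref{hurwitz} now gives
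\begin{equation}\label{final}
\Delta_d\sim A^{d-\ell}\Delta_\ell\,E\sim c\,c\,W\,E.
\end{equation}
Here $W$ is a good word in $S$ containing the letters of $W_0$, and the letters of $E$ miss $F_\ell$.

Let $H$ be a smooth member of the pencil, and let $X^\circ=X_d\sm H$. This is the Milnor fiber of $x^d+y^d+z^d$, so it is simply connected. It is an exact Lefschetz fibration over $\C$. By \eqref{final}, it has a distinguished system of vanishing paths whose first two vanishing cycles are isotopic. These cycles are exact, so they are Hamiltonian isotopic. After a deformation of the Liouville structure, the two thimbles therefore glue to a Lagrangian sphere \cite[\S16g]{seidelbook}; see also \cite{amp}. A closed exact Lagrangian persists under Liouville deformations, and the Liouville flow contracts it into a fixed compact domain. So this matching sphere is smoothly isotopic to a sphere $L\subset X^\circ$ which is Lagrangian for the Fubini--Study form. All smooth surfaces of degree $d$ are symplectomorphic, so the choice of $X_d$ does not matter.

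\begin{prop}\label{pi1}
We have $\pi_1(X^\circ\sm L)\cong\pi_1(X_d\sm L)\cong G$.
\end{prop}
\begin{proof}
A neighborhood of $L$ is a disc bundle in $T^*S^2$, fibered by annuli with core $c$. Removing $L$ from it leaves a space which retracts onto $\RP^3$, with fundamental group generated by $c$. By van Kampen's theorem, $\pi_1(X^\circ\sm L)$ is the quotient of $\pi_1F_d$ by $c^2$ and the letters of $W$ and $E$.

First kill $\pi_1(S\sm\bb)$, which is allowed by Proposition \ref{gen}(ii). The quotient is
$$\FF*\Pi,\qquad \Pi=\pi_1F_d/\langle\!\langle\pi_1S\rangle\!\rangle.$$
The letters of $E$ miss $\bb$, so they are conjugate into $\Pi$. They normally generate $\Pi$, because $X^\circ$ is simply connected and all the other letters lie in $S$. This leaves $\FF$. The remaining relations lie in $\ker(\FF\to G)$, and they normally generate it by Proposition \ref{gen}(ii). So we obtain $G$.

Adding $H$ kills its meridian. This is a boundary curve of $F_d$, which misses $\bb$ and is already trivial in $G$.
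\end{proof}

\begin{prop}\label{homology}
The sphere $L$ is homologous to a vanishing cycle.
\end{prop}
\begin{proof}
Let $H^\perp\subset H_2(X_d,\Z)$ be the primitive lattice. For $d\ge4$, the classes of vanishing cycles are exactly the $v\in H^\perp$ with $v^2=-2$ and $v\cdot H^\perp=\Z$ \cite{ebeling,beauville}. The class $[L]$ lies in $H^\perp$ and has square $-2$. Since $G$ is perfect, $H_1(X^\circ\sm L)=0$. So some class in $H_2(X^\circ)$ has intersection number $1$ with $L$, and this class lies in $H^\perp$.
\end{proof}

\noindent
This completes the proof of Theorem \ref{groups}.

\section{Degenerations of $X_d$}
\noindent
It remains to find a group which no vanishing cycle can have. By a nodal degeneration we mean a proper holomorphic family over a disc whose central fiber has only ordinary double points and whose other fibers are smooth. We do not assume that it lies in $\PP^3$.

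\begin{prop}\label{kahler}
Let $X'$ be a compact complex surface with $c_1^2>0$, and let $L'\subset X'$ be a vanishing cycle of a nodal degeneration. Then $\pi_1(X'\sm L')$ is the fundamental group of a smooth projective surface.
\end{prop}
\begin{proof}
The minimal resolution of the central fiber is diffeomorphic to $X'$, with $L'$ corresponding to one of the exceptional curves. It has $c_1^2>0$, so it is projective. Contracting that curve gives a projective surface $Y$ with one node, and $\pi_1(X'\sm L')=\pi_1(Y_{\mathrm{reg}})$.

Regard $Y$ as an orbifold, and let $\mathcal P$ be the projective fourfold underlying $\PP(T_Y\oplus\mathcal O)$. Over the node it is modeled on $(\C^2\times\PP^2)/\pm1$, so its singular locus has dimension $1$. The smooth locus $\mathcal P_{\mathrm{reg}}$ contains a $\PP^2$-bundle over $Y_{\mathrm{reg}}$ with complement of codimension $2$. Hence $\pi_1(\mathcal P_{\mathrm{reg}})=\pi_1(Y_{\mathrm{reg}})$. The intersection of two general hyperplane sections of $\mathcal P$ is a smooth projective surface inside $\mathcal P_{\mathrm{reg}}$. It has the same fundamental group, by the Lefschetz theorem for quasi-projective varieties \cite{gm}.
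\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Thompson's group $V$ is finitely presented and simple, it contains an involution $t$, and it is acyclic \cite{sw}. We follow \cite{hr}. By acyclicity, $\Omega_3^{\mathrm{spin}}(BV)=0$. So $\RP^3$, with the spin structure induced from $T^*S^2$ and the map to $BV$ given by $t$, bounds a spin $4$-manifold over $BV$. By surgery in the interior, we may assume that its fundamental group is $V$. Gluing in the disc bundle of Euler number $-2$ gives a closed spin manifold $M$, which is simply connected because $t$ normally generates $V$.

For all large $d$, Theorem \ref{groups} now gives a Lagrangian sphere $L\subset X_d$, homologous to a vanishing cycle, with $\pi_1(X_d\sm L)\cong V$. Suppose that $(X_d,L)$ were homeomorphic to a pair $(X',L')$ as in the statement. Both spheres have square $-2$, so the homeomorphism preserves orientation. Hence $c_1^2(X')=d(d-4)^2>0$. By Proposition \ref{kahler}, $V$ would be a K\"ahler group. Napier and Ramachandran \cite{nr} proved that it is not.
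\end{proof}

\begin{remark}
The same construction of $M$ works for any finitely presented group which is normally generated by an involution and has $H_1=H_2=H_3=0$. For example, the finite simple groups $M_{23}$, $J_4$ and $Ly$ qualify; see the table in \cite{hr}. So each of them is the group of a Lagrangian sphere in every smooth surface of sufficiently large degree in $\PP^3$.
\end{remark}

\end{document}
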